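\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\ord}{ord}

\title[The Sharp Constant in Discrete Restriction]{The Sharp Constant in the
Discrete Restriction Problem for the Parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The discrete restriction problem for the parabola concerns the least constant
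$K_6(N)$ for which
$\|\sum_{n\le N}a_ne(nx+n^2t)\|_{L^6(\T^2)}\le K_6(N)\|a\|_{2}$.
It was recently shown that $K_6(N)^6$ has order $\log N$. In this paper, we prove
the asymptotic formula $K_6(N)^6\sim\frac{4\sqrt3}{\pi}\log N$. The constant is
approached by Gaussian coefficients, and exceeds the constant $18/\pi^2$ in the
quadratic case of Vinogradov's mean value theorem.

We also show that every asymptotically extremal sequence is spread over
$N^{1-o(1)}$ frequencies.
\end{abstract}

\maketitle

\section{Introduction}

A classical inequality of Strichartz bounds the $L^6(\mathbb{R}^2)$ norm of
$\int f(\xi)e(\xi x+\xi^2t)\,d\xi$ by a constant multiple of $\|f\|_2$, where
$e(x)=e^{2\pi ix}$. Foschi~\cite{Foschi} and Hundertmark and
Zharnitsky~\cite{HZ} showed that the sixth power of the best constant is
$\pi/\sqrt3$, and that it is attained by Gaussians. To state the periodic
analogue, define
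\begin{equation*}
  \E a(x,t):=\sum_{n=1}^Na_ne(nx+n^2t),\qquad
  \Lambda(a):=\int_{\T^2}|\E a|^6 .
\end{equation*}
The \emph{discrete restriction problem} at the critical exponent asks for the size of
\begin{equation*}
  K_6(N)^6:=\max_{\|a\|_2=1}\Lambda(a).
\end{equation*}

By orthogonality, $\Lambda(a)$ is a weighted count of the solutions of
\begin{equation}\label{eq:system}
  x_1+x_2+x_3=y_1+y_2+y_3,\qquad x_1^2+x_2^2+x_3^2=y_1^2+y_2^2+y_3^2 .
\end{equation}
For the constant sequence $a_n=N^{-1/2}$, work of Rogovskaya~\cite{Rog}, refined
by Blomer and Br\"udern~\cite{BB}, gives
\begin{equation*}
  \Lambda(a)\sim\frac{18}{\pi^2}\log N\qquad(\tfrac{18}{\pi^2}=1.823\ldots).
\end{equation*}

Upper bounds for general coefficients have been harder to obtain.
Bourgain~\cite{Bourgain} proved that $K_6(N)\le\exp(c\log N/\log\log N)$, and the
decoupling theorem of Bourgain and Demeter~\cite{BD} gave a second proof that
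$K_6(N)\ll N^\epsilon$. Guth, Maldague and Wang~\cite{GMW} reduced the loss to a
power of $\log N$, and Guo, Li and Yung~\cite{GLY} to $(\log N)^{2+\epsilon}$. The
strongest result to date is due to Deng, Fan, Guo, Guo and Luo~\cite{DFGGL} and,
independently, to Li and Yung~\cite{LY}, who showed that
\begin{equation}\label{eq:order}
  K_6(N)^6\asymp\log N .
\end{equation}
This leaves open whether $K_6(N)^6/\log N$ converges, and what the periodic
counterpart of Foschi's constant should be. Our main theorem answers both
questions.

\begin{theorem}\label{thm:main}
As $N\to\infty$,
\begin{equation*}
  K_6(N)^6=\big(C_0+o(1)\big)\log N,\qquad C_0:=\frac{4\sqrt3}{\pi}=2.205\ldots.
\end{equation*}
\end{theorem}

Thus $C_0$ is the Euclidean constant $\pi/\sqrt3$ multiplied by the arithmetic
factor $12/\pi^2$. The proof also shows that sparse sequences cannot be extremal.

\begin{theorem}\label{thm:spread}
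Suppose that $a=a^{(N)}$ satisfies $\|a\|_2=1$ and $\Lambda(a)\sim C_0\log N$. For
any $\epsilon>0$,
\begin{equation*}
  \sum_{|a_n|^2>N^{-1+\epsilon}}|a_n|^2=o(1).
\end{equation*}
\end{theorem}

We divide $\Lambda(a)$ according to the size of $|\E a|^2$. For every $a$, the
values below $N^{7/10}$ contribute at most $(2.1+o(1))\log N$. The values above
$N^{7/10}$ are negligible unless $a$ is dense in some arithmetic progression.
Since $2.1<C_0$, this reduces the problem to sequences supported on a few
progressions, and we never need an inverse theorem for the small values.

For such sequences we parametrize the solutions of~\eqref{eq:system} and apply
the Cauchy--Schwarz inequality. The six variables can be split into two triples
in two essentially different ways, and each splitting loses a factor at
certain primes. We use one splitting within suitable $p$-adic boxes and the other
to sum over the boxes, which loses nothing.

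Several ingredients come from earlier work. We use the weak type estimate
of~\cite{DFGGL}, recalled in~\eqref{eq:weak}. Averaging over translations of prime
order $\ell$ with weights $\log\ell$ is due to Wei~\cite{Wei}, who credits an
argument of Lewko for the squares. We apply it to square functions, in the
spirit of~\cite{GMW}. Section~\ref{sec:high} begins with Bourgain's major arc form
of the Stein--Tomas argument~\cite{Bourgain}, and the use of rotations in
\S\ref{sec:structured} is a discrete form of the proofs in~\cite{Foschi,HZ}.

\section*{Directions for Further Research}

In~\cite{DFGGL}, the upper bound in~\eqref{eq:order} is proved with $N$ replaced
by the cardinality of the support of $a$. One may ask whether the constant $C_0$
remains valid in that form. Our argument uses the diameter of the support in an
essential way.

It would also be interesting to find the sharp constants in the logarithmic
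estimates of Herr and Kwak~\cite{HK} on $\T^2$ and of Wei~\cite{Wei} on $\T^d$, and
to obtain a rate of convergence in Theorem~\ref{thm:main}.

\section{Analysis of the Small Values}\label{sec:low}

In this section, we fix notation and bound the contribution of the small values
of $|\E a|^2$ with an explicit constant.

We write $L=\log N$. All objects may depend on $N$, which tends to infinity along
a sequence. We write $A\lessapprox B$ for $A\le N^{o(1)}B$, and $A\approx B$ if
$A\lessapprox B\lessapprox A$. A \emph{progression} is a finite arithmetic
progression, and its \emph{length} is its number of terms. We will use the
estimate~\cite[Theorem~1.1]{DFGGL}
\begin{equation}\label{eq:weak}
  \|\E a\|_{L^{6,\infty}(\T^2)}\ll\|a\|_2 ,
\end{equation}
in which the implied constant is absolute.

A \emph{density} is a finite sum $g=\sum_\alpha|\E a_\alpha|^2$ with
$\sum_\alpha\|a_\alpha\|_2^2\le1$. Equivalently,
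\begin{equation*}
  g(x,t)=\sum_{m,n\le N}\gamma_{mn}\,e\big((m-n)x+(m^2-n^2)t\big),
\end{equation*}
where $(\gamma_{mn})$ is positive semidefinite with trace at most $1$. Write
$\bar g=\int g$. The frequencies with $m\ne n$ are distinct, so
\begin{equation*}
  \Var(g):=\int(g-\bar g)^2=\sum_{m\ne n}|\gamma_{mn}|^2 .
\end{equation*}
Since $L^{3,\infty}$ is normable, \eqref{eq:weak} gives $\|g\|_{L^{3,\infty}}\ll1$.

Let $\Pi_qg(x,t)=q^{-1}\sum_{b\bmod q}g(x+b/q,t)$. This operator retains the terms
with $q\mid m-n$, so $\Pi_qg$ is a density which is constant on the cosets of
$(q^{-1}\Z/\Z)^2$.

\begin{lemma}\label{lem:prime}
For any density $g$ and odd prime $\ell$, we have
\begin{align}
  \int_{g>2\ell}g^2&\le8\Var(\Pi_\ell g),\label{eq:prime}\\
  \int|g-\bar g|^3&\ll L\Var(g).\label{eq:cube}
\end{align}
\end{lemma}

\begin{proof}
Let $O$ be a coset of $(\ell^{-1}\Z/\Z)^2$, and let $\mathbb{E}_O$ denote the
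average over $O$. An unordered pair of residues modulo $\ell$ is determined by its
sum and its sum of squares. This gives
\begin{equation}\label{eq:orbit}
  \mathbb{E}_O\,g^2\le2(\Pi_\ell g)^2
\end{equation}
when $g=|\E a|^2$, and the general case follows by Minkowski's inequality. Since
$g\le\ell\,\Pi_\ell g$, the set where $g>2\ell$ lies in the cosets where
$\Pi_\ell g>2$. On these $\Pi_\ell g\le2(\Pi_\ell g-\bar g)$, which
proves~\eqref{eq:prime}.

The set where $g\le10$ contributes at most $10\Var(g)$ to~\eqref{eq:cube}.
Elsewhere $g\ll\sum_{2<\ell<g/2}\log\ell$. We conclude by applying~\eqref{eq:prime}
and the bound $\sum_{\ell\mid m-n}\log\ell\le L$ for $m\neq n$.
\end{proof}

In particular $\Lambda(a)\ll L\|a\|_2^6$, and for $\|a\|_2,\|a'\|_2\le1$ we have
\begin{equation}\label{eq:lip}
  |\Lambda(a)-\Lambda(a')|\ll L\|a-a'\|_2 .
\end{equation}

\begin{proposition}\label{prop:low}
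Let $w=|\E a|^2$. Uniformly for $\|a\|_2\le1$ and $T\ge1$,
\begin{equation*}
  \int_{w\le T}w^3\le3\|a\|_2^6\log T+o(L).
\end{equation*}
\end{proposition}

\begin{proof}
By homogeneity we may assume that $\|a\|_2=1$, and then that $T\le N$. Fix an odd
prime $\ell$. Let $u_r$ be the part of $\E a$ with $n\equiv r\pmod\ell$, let
$m_r=\ell\|u_r\|_2^2$, and put
\begin{equation*}
  h=\sum_{m_r>0}m_r^{-1/2}|u_r|^2 .
\end{equation*}
We have $\sum m_r=\ell$ and $\sum m_r^{1/2}\le\ell$. Thus $\int h\le1$ and
$\Var(h)\le1/\ell$, and H\"older's inequality gives
\begin{equation}\label{eq:holder}
  w\le\ell h,\qquad\Big(\sum_r|u_r|^{4/3}\Big)^3\le\ell h^2 .
\end{equation}

Each $|u_r|$ is constant on a coset $O$ as above. Let $O'\subset O$ be the set
where $w>\ell$, so that $|O'|\le2(\Pi_\ell w)^2$ by~\eqref{eq:orbit}. Two distinct
vectors $(e((br+b'r^2)/\ell))_{r\bmod\ell}$ have inner product of modulus at most
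$\sqrt\ell$. Hence the map sending the values of the $u_r$ at one point of $O$ to
the values of $\E a$ on $O'$ has $\ell^2\to\ell^2$ norm at most
$(\ell+|O'|\sqrt\ell)^{1/2}$. Its $\ell^1\to\ell^\infty$ norm is at most $1$. By the
Riesz--Thorin theorem and~\eqref{eq:holder},
\begin{equation*}
  \sum_{O'}w^2\le(1+|O'|\ell^{-1/2})\,\ell^2h^2 .
\end{equation*}
On $O'$ we have $w-\ell\le w(1-1/h)$, so
\begin{equation*}
  \mathbb{E}_O(w-\ell)_+^2\le(1+|O'|\ell^{-1/2})(h-1)_+^2 .
\end{equation*}
We use this where $\Pi_\ell w\le\ell^{1/8}$. On the other cosets we
use~\eqref{eq:orbit}, followed by~\eqref{eq:cube} for $\Pi_\ell w$. For large $\ell$,
the result is
\begin{equation*}
  \int(w-\ell)_+^2\le\frac{1+2\ell^{-1/4}}{\ell}
  +O\big(\ell^{-1/8}L\Var(\Pi_\ell w)\big).
\end{equation*}

Multiply by $\log\ell$ and sum over $L^{16}<\ell\le T$. The right side sums to at
most $\log T+O(1)$. If $L^{17}\le w\le T$, the integrand on the left sums to
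$(\frac13+o(1))w^3$ by the prime number theorem. Finally, the set where $w<L^{17}$
contributes $O(\log L)$ to $\int w^3$, by~\eqref{eq:weak}.
\end{proof}

\begin{remark}
Taking $T=N$ already gives $K_6(N)^6\le(3+o(1))\log N$.
\end{remark}

\section{Analysis of the Large Values}\label{sec:high}

In this section, we show that the large values of $|\E a|^2$ are negligible when
the support of $a$ is sparse in every progression.

\begin{proposition}\label{prop:high}
Fix $\delta_0>0$. Let $a\ge0$ have support $A$, with $\|a\|_2\le1$,
$a_n^2\lessapprox1/M$ and $|A|\lessapprox M$. Suppose that every progression of
length $M$ contains at most $MN^{-\delta_0}$ elements of $A$. Then $w=|\E a|^2$
satisfies
\begin{equation*}
  \int_{w>N^{7/10}}w^3=o(1).
\end{equation*}
\end{proposition}

Suppose that this fails. Then along a subsequence there is $H\in[N^{7/10},N]$ for
which $E=\{H<w\le2H\}$ has measure $\gtrapprox H^{-3}$. Put
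\begin{equation*}
  m(t)=\int_\T\one_E\,w\,dx\le1,\qquad\mathfrak m=\int_\T m(t)\,dt\gtrapprox H^{-2}.
\end{equation*}
The probability measure $d\varpi=\mathfrak m^{-1}m(t)\,dt$ has density
$\lessapprox H^2$. We first determine its structure.

\begin{lemma}\label{lem:pairs}
There are $Q\ge1$ and $\beta>0$, with $Q\beta\approx H^{-2}$ and
$Q^3\beta\lessapprox N^{-1/5}$, such that the following holds. The set of $(s,t)$
for which $t-s$ lies within $\beta$ of a rational with denominator at most $Q$ has
$\varpi\otimes\varpi$-measure $\gtrapprox1$.
\end{lemma}

\begin{proof}
Let $\mathcal K(x,t)=\sum_{n\le N}e(nx+n^2t)$ and $G=\one_E\,\E a$. By
Cauchy--Schwarz,
\begin{equation*}
  \mathfrak m^2=|\langle G,\E a\rangle|^2\le\sum_{n\le N}|\widehat G(n,n^2)|^2
  =\langle\mathcal K*G,G\rangle .
\end{equation*}
Let $\mathfrak M(T)$ be the set of $t$ with $\|qt\|\le T/N^2$ for some $1\le q\le T$.
For $0<T\le N$, Dirichlet's theorem and Weyl's inequality give
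$|\mathcal K(x,t)|\lessapprox N/\sqrt T$ when $t\notin\mathfrak M(T)$.

Put $P=(N/H)^2\le N^{3/5}$, fix a small $\delta>0$, and let $P_0=PN^{-\delta}$.
Choose a smooth $\psi$ with $\one_{[-1,1]}\le\psi\le\one_{[-2,2]}$, and set
\begin{equation*}
  \chi(t)=\sum_{q\le P_0}\ \sum_{b\in\Z,\,(b,q)=1}\psi\Big(\frac{qN^2}{P_0}\Big(t-\frac bq\Big)\Big).
\end{equation*}
The summands have disjoint supports, and $\chi=1$ on $\mathfrak M(P_0)$. We have
$\widehat\chi(0)=o(1)$. The bound $|c_q(j)|\le(q,j)$ for Ramanujan sums and the decay
of $\widehat\psi$ give $|\widehat\chi(j)|\lessapprox P_0/N^2\lessapprox N^{-\delta}\mathfrak m$
for $j\ne0$. The Fourier coefficient of $\mathcal K\chi$ at $(n,j)$ is
$\one_{[1,N]}(n)\widehat\chi(j-n^2)$, and $\|G\|_2^2=\mathfrak m$. Hence
$\langle(\mathcal K\chi)*G,G\rangle=o(\langle\mathcal K*G,G\rangle)$.

Since $\int|G|\,dx\le m(t)/\sqrt H$, it follows that
\begin{equation*}
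  H\ll\iint(1-\chi(t-s))\sup_x|\mathcal K(x,t-s)|\,d\varpi(s)\,d\varpi(t).
\end{equation*}
The integrand is $\lessapprox HN^{\delta/2}$ everywhere, and
$\lessapprox HN^{-\delta/2}$ unless $t-s\in\mathfrak M(PN^\delta)$. So the latter
event has measure $\gtrapprox N^{-\delta/2}$. Let $\delta\to0$ slowly, and restrict
the denominator to a dyadic range $(Q/2,Q]$. We obtain the lemma with
$Q\lessapprox P$ and $\beta\approx P/(QN^2)$.
\end{proof}

A \emph{Farey set of size $T$} is a subset of $\T$ of the form
\begin{equation}\label{eq:farey}
  \mathcal T=\Big\{t_0+\frac{b}{Bv}+t':\ b\in\Z,\ 1\le v\le V,\ |t'|\le2\beta\Big\},
\end{equation}
where $B,V$ are positive integers and $BV^2\le T$. Its Lebesgue measure is at most
$4\beta T$. The next lemma is a simple instance of the principle, familiar
from~\cite{KM}, that many large pairwise common divisors come from one common
divisor.

\begin{lemma}\label{lem:farey}
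Some Farey set $\mathcal T$ of size $Q$ has $\varpi(\mathcal T)\gtrapprox1$.
\end{lemma}

\begin{proof}
Fix $\gamma\in\Q/\Z$ of order $r$. Let $\alpha$ and $\alpha-\gamma$ have orders $q$
and $q'$. At each prime, the two largest of the valuations of $q,q',r$ agree.
Hence $B=(q,q',r)$ and $v=(q,q')/B$ satisfy $Bv^2=qq'/r$. Let $\gamma_0$ be the sum of
the $p$-primary components of $\gamma$ over the primes with $\ord_pq>\ord_pq'$. Then
$\alpha-\gamma_0$ has order $(q,q')=Bv$. There are at most $\tau(r)^2$ choices for
$(B,\gamma_0)$, where $\tau$ is the divisor function. We have shown the following.
\begin{itemize}
\item[$(*)$] The $2\beta$-neighborhood of the set of $\alpha$ with $qq'\le rT$ is
covered by $\tau(r)^2$ Farey sets of size $T$.
\end{itemize}

By Lemma~\ref{lem:pairs} and Cauchy--Schwarz, there is a set of triples $(s,s',t)$
of $\varpi^{\otimes3}$-measure $\gtrapprox1$ for which $t-s$ and $t-s'$ lie within
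$\beta$ of elements $\alpha,\alpha'$ of orders $q,q'\le Q$. Then $s'-s$ lies within
$2\beta$ of $\gamma=\alpha-\alpha'$, which has order $r\le Q^2$. An arc of length
$4\beta$ contains $O(1+\beta T^2)$ elements of order at most $T$. We distinguish
three cases.

If $r\le q$, fix $(s,t)$. There are $O(1)$ choices for $\alpha$, and $rq'\le qQ$. By
$(*)$ with $\alpha$ and $\gamma$ interchanged, $s'$ lies in one of $\lessapprox1$
Farey sets of size $Q$.

If $q<r\le\beta^{-1/2}$, fix $(s,s')$. There are $O(1)$ choices for $\gamma$, and
$qq'\le rQ$. Thus $t$ lies in one of $\lessapprox1$ Farey sets of size $Q$.

If $T<r\le2T$ with $\beta^{-1/2}\le T\le Q^2$, again fix $(s,s')$. Now $t$ lies in
one of $\lessapprox\beta T^2$ Farey sets of size $Q^2/T$. Their total
$\varpi$-measure is $\lessapprox H^2\beta^2Q^4\lessapprox N^{-1/5}$. So this case is
negligible, and one of the first two gives the lemma.
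\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let $\mathcal T$ be the set given by Lemma~\ref{lem:farey}, written as
in~\eqref{eq:farey}. Then
\begin{equation}\label{eq:L4}
  \int_{\mathcal T}\int_\T w^2\,dx\,dt\ge H\mathfrak m\,\varpi(\mathcal T)\gtrapprox H^{-1}.
\end{equation}
Put $J=\lfloor(8BV\beta)^{-1}\rfloor$, so that $V/J\lessapprox H^{-2}$. If $F_J$ is
the Fej\'er kernel, with frequencies $|j|<J$, then
$\one_{\mathcal T}(t)\ll J^{-1}\sum_{v\le V}F_J(Bv(t-t_0))$. Also
\begin{equation*}
  \int_\T w^2\,dx=\sum_{h,k}\Gamma(h,k)e(2hkt),\qquad
  \Gamma(h,k)=\sum_na_na_{n+h}a_{n+k}a_{n+h+k}.
\end{equation*}
After inserting the majorant in~\eqref{eq:L4}, the terms with $hk=0$ contribute
$O(V/J)$, which is negligible. By the divisor bound,
\begin{equation}\label{eq:boxes}
  \sum_{\substack{B\mid2hk\\0<|2hk|\le BVJ}}\Gamma(h,k)\gtrapprox\frac JH\gtrapprox\sqrt{VJ}.
\end{equation}

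Write $B=B_1B_2$ with $B_1\mid2h$ and $B_2\mid k$, and split into dyadic ranges. This
covers the sum by $\lessapprox1$ sums in which $h$ and $k$ run over progressions of
lengths $T_1$ and $T_2$, with $T_1T_2\ll VJ$. The number of elements of $A$ in a
progression of length $T$ is at most
\begin{equation*}
  \min\big(T,\ N^{-\delta_0}(M+T),\ |A|\big)\lessapprox(N^{-\delta_0}MT)^{1/2}.
\end{equation*}
Since $n$, $n+h$ and $n+k$ all lie in $A$, each of these sums is
$\lessapprox N^{-\delta_0}\sqrt{T_1T_2}$. This contradicts~\eqref{eq:boxes}.
\end{proof}

\section{Decomposition of an Extremal Sequence}\label{sec:decomp}

In this section, we split a nearly extremal sequence into a structured part and
a part covered by Proposition~\ref{prop:high}.

Call a solution $(\bx,\by)$ of~\eqref{eq:system} \emph{trivial} if $\by$ is a
permutation of $\bx$. In a nontrivial solution, $x_i\ne y_j$ for all $i,j$. We will
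use two descriptions of the system. First, let $\omega=e(1/3)$ and
$\zeta(\bx)=x_1+\omega x_2+\omega^2x_3$. Then~\eqref{eq:system} says that $\bx$ and
$\by$ have the same sum and that $|\zeta(\bx)|=|\zeta(\by)|$. Second, the solutions are
exactly the sextuples
\begin{equation}\label{eq:param}
\begin{split}
  X&:=(x_1,x_2,y_3)=(s+\xi,\ s+\eta,\ s+\xi+\eta),\\
  X'&:=(y_1,y_2,x_3)=(s+\xi',\ s+\eta',\ s+\xi'+\eta'),
\end{split}
\qquad\xi\eta=\xi'\eta'.
\end{equation}
By the divisor bounds in $\Z[\omega]$ and $\Z$, \emph{any three coordinates extend to
$\lessapprox1$ nontrivial solutions}.

Let $N^{7/10}\le M\le N$. We call $b\ge0$ \emph{structured at length $M$} if
$\|b\|_2\le1$, if $b_n^2\approx1/M$ on the support of $b$, and if this support is a
disjoint union of $R\lessapprox1$ sets
\begin{equation*}
  A_j\subset P_j=\{n_j+D_jt:0\le t<M\},\qquad|A_j|\approx M .
\end{equation*}
Write $U_j=\E(b\one_{A_j})$ and $D_{ij}=\gcd(D_i,D_j,n_i-n_j)$, and define
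\begin{equation}\label{eq:dist}
  \dd(i,j)=\frac{\big((n_i-n_j)^2+(D_i+D_j)^2M^2\big)^{1/2}}{2MD_{ij}} .
\end{equation}
The \emph{hull} of a finite set is the shortest progression containing it. The hull
of $P_i\cup P_j$ has length $\asymp M\dd(i,j)$. Given $\Delta\ge2$, we call $i$ and $j$
\emph{close} if $\dd(i,j)\le\Delta^4$, and we put
\begin{equation}\label{eq:Psi}
  \Psi=\sum_{i,j,k\text{ pairwise close}}U_iU_jU_k .
\end{equation}

\begin{proposition}\label{prop:decomp}
Suppose that $a\ge0$, $\|a\|_2=1$ and $\Lambda(a)/L\to C\ge C_0$. Along a subsequence,
there is $\gamma\in(\frac7{10},1]$ such that the $n$ with $a_n^2\approx N^{-\gamma}$
carry mass $1-o(1)$. Moreover, there is a sequence $b$, structured at length
$M=\lceil N^\gamma\rceil$, with $\|b\|_2^2\to m_0$, and there is $\Delta\approx1$, such
that
\begin{equation*}
  C\le\limsup\frac{\|\Psi\|_2^2}{L}+\frac{21}{10}(1-m_0)^3 .
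\end{equation*}
\end{proposition}

We first show that sums over unrelated progressions are rarely large together.

\begin{lemma}\label{lem:separate}
Let $\|f\|_2,\|f'\|_2\le1$. Suppose that $f$ is supported on $\{n_0+Dt:0\le t<M\}$
and that $|f_n'|^2\lessapprox1/M$. Put $w=|\E f|^2$, $w'=|\E f'|^2$ and
\begin{equation*}
  \mathcal H=\Big\{n_0+\frac{Dc}{2k}:\ c,k\in\Z,\ 1\le k\le\Delta,\ |c|\le\Delta M\Big\}.
\end{equation*}
Uniformly for $H,\Delta\ge1$,
\begin{equation*}
  \int_{\min(w,w')>H}\min(w,w')^3\lessapprox H^{-1}+\big(\Delta^{-1}+\|f'\one_{\mathcal H}\|_2^2\big)^{1/3}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\tilde x=D(x+2n_0t)$ and $\tilde t=D^2t$. Then $w$ is a trigonometric polynomial
of degrees less than $M$ and $M^2$ in these variables. Let $\mathcal B\subset\T^2$ be
the set where $\|\tilde x\|\le1/(4M)$ and $\|\tilde t\|\le1/(4M^2)$, and let
$w^*(z)=\sup_{z+\mathcal B}w$. The Sobolev and Bernstein inequalities give
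$\|w^*\|_3\ll\|w\|_3\lessapprox1$.

The kernel $\Phi=F_M(\tilde x)F_{M^2}(\tilde t)$ has integral $1$ and satisfies
$\one_{\mathcal B}/|\mathcal B|\ll\Phi$. Thus $g=w'*\Phi$ is a density, and
by~\eqref{eq:cube},
\begin{equation*}
  \int_{w>H}w^2w'\ll\int_{w^*>H}(w^*)^2g
  \le\frac{\|w^*\|_3^3}{H}+\|w^*\|_3^2\|g-\bar g\|_3
  \lessapprox H^{-1}+\Var(g)^{1/3}.
\end{equation*}
By the Fourier support of $\Phi$, a pair $m\ne n$ contributes to $\Var(g)$ only if
$m-n=Dh$ with $|h|<M$, and $2h(m-n_0)/D$ is an integer of size at most $2M^2$. If
$2(m-n_0)/D=c/k$ in lowest terms, there are at most $\min(2M/k,4M^2/|c|)$ such
$h\ne0$. This is at most $4M/\Delta$ when $m\notin\mathcal H$. Hence
$\Var(g)\lessapprox\Delta^{-1}+\|f'\one_{\mathcal H}\|_2^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
\emph{The size of the coefficients.} Along a subsequence, the distribution of
$-L^{-1}\log a_n^2$ under the weights $a_n^2$ converges to a probability measure on
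$[0,1]$. Suppose that this is not a point mass. Then some $\gamma'$ which is not an atom
divides it into masses $m$ and $1-m$, with $0<m<1$.

Delete the $n$ with $|L^{-1}\log a_n^2+\gamma'|<\delta$, leaving two parts. If a
solution meets both parts, the product of its six coefficients is at most $N^{-\delta}$
times the square of the product of the three largest. So the nontrivial solutions of
this kind have total weight $\lessapprox N^{-\delta}$. The trivial solutions have weight
at most $6$.

The two parts therefore contribute additively to $\Lambda$. Let
$C^*=\limsup K_6(N)^6/L$. Letting $\delta\to0$ and using~\eqref{eq:lip}, we find that
$C\le C^*(m^3+(1-m)^3)$. This is a contradiction if $C=C^*$. We assume $C=C^*$ for the
rest of the proof. This case suffices for Theorem~\ref{thm:main}, which in turn shows
that no other $C\ge C_0$ occurs.

The limit is thus a point mass at some $\gamma\le1$. After deleting mass $o(1)$, we
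have $a_n^2\approx1/M$ on the support $A$ of $a$. Since $|\E a|^2\le|A|\lessapprox M$,
Proposition~\ref{prop:low} gives $3\gamma\ge C_0$, and so $\gamma>\frac7{10}$.

\emph{Extraction of progressions.} Choose progressions $P_1,P_2,\ldots$ of length $M$
in turn, making $A_j=(A\cap P_j)\setminus\bigcup_{i<j}P_i$ as large as possible. Let
$b^\delta$ be the restriction of $a$ to the union of the $A_j$ with
$|A_j|\ge MN^{-\delta}$. Along a subsequence, $\|b^\delta\|_2^2\to m_\delta$ for each
rational $\delta>0$. Let $m_0=\lim_{\delta\to0}m_\delta$. If $\delta_N\to0$ slowly enough,
then $b=b^{\delta_N}$ is structured and $\|b\|_2^2\to m_0$.

Fix a rational $\delta_0>0$, and put $b_0=a-b^{\delta_0}$ and $U_0=\E b_0$.
Propositions~\ref{prop:low} and~\ref{prop:high} give
\begin{equation}\label{eq:b0}
  \Lambda(b_0)\le\big(\tfrac{21}{10}(1-m_0)^3+o(1)\big)L .
\end{equation}

\emph{Separation.} Declare the index $0$ to be close only to itself. Let
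$\Delta\approx1$ tend to infinity, and let $\mathcal H$ be the set attached to $P_i$ in
Lemma~\ref{lem:separate}. Its integer points lie in $O(\Delta^2)$ progressions of length
$M$, so $\|b_0\one_{\mathcal H}\|_2^2\le\Delta^{-1}$ for large $N$.

Suppose that $|P_j\cap\mathcal H|>M/\Delta$. Then for some $k\le\Delta$, the progression
$P_j$ shares more than $M/\Delta^2$ terms with $P'=\{n_i+D'c:|c|\le2\Delta M\}\supset P_i$,
where $D'=D_i/(2k)$. The least common multiple of $D_j$ and $D'$ is then
$\ll\min(\Delta^2D_j,\Delta^3D')$, so the hull of $P_j\cup P'$ has length
$O(\Delta^3M)$. Thus $i$ and $j$ are close.

Fix $\epsilon>0$ and write $W_j=|U_j|^2$. If $i$ and $j$ are not close, we conclude from
Lemma~\ref{lem:separate} that
\begin{equation}\label{eq:far}
  \int_{\min(W_i,W_j)>N^{\epsilon/2}}\min(W_i,W_j)^3\lessapprox\Delta^{-1/3},
\end{equation}
where the factor $N^{o(1)}$ does not depend on $\Delta$, $\epsilon$ or $\delta_0$.

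Let $E=\{|\E(b+b_0)|^2>N^\epsilon\}$ and $W=\max_{0\le j\le R}W_j$. Then
$W\gtrapprox N^\epsilon$ on $E$, and $\int W^3\lessapprox1$. A product of six factors
$|U_l|$ in which two indices $i,j$ are not close is at most
$W^{5/2}\min(W_i,W_j)^{1/2}$. By~\eqref{eq:far} and H\"older's inequality, its integral
over $E$ is $\lessapprox N^{-\epsilon/4}+\Delta^{-1/18}$. There are $\lessapprox1$ such
products, so we may choose $\Delta\approx1$ so that their total is $o(1)$. Expanding the
sixth power gives
\begin{equation*}
  \int_E|\E(b+b_0)|^6=\int_E|\Psi|^2+\int_E|U_0|^6+o(1).
\end{equation*}
The complement of $E$ contributes at most $(3\epsilon+o(1))L$ to $\Lambda(b+b_0)$. Since
$\|a-b-b_0\|_2^2\to m_{\delta_0}-m_0$, the proposition follows from~\eqref{eq:lip}
and~\eqref{eq:b0} on letting $\epsilon,\delta_0\to0$.
\end{proof}

\section{Divisors of a Typical Solution}\label{sec:typical}

In this section and the next, $b$ is structured at length $M$. We first show that
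solutions with unusual multiplicative structure can be discarded.

Let $\mu$ be the measure with $\mu(n)=b_n^2$. Let $\nu$ be the measure on nontrivial
solutions which gives $(\bx,\by)$ the weight $\prod_ib_{x_i}b_{y_i}$. Each coordinate lies
in one $A_j$, so a solution determines six progressions $P_j$. Let $D$ be the step of the
hull of their union. Given $\Delta_1\approx1$ with $\Delta_1\ge3$, call the solution
\emph{local} if this hull has length at most $\Delta_1M$. In that case
$D_j/D\lessapprox1$ for each of the six steps.

For a set $\mathcal S$ of integers, the local solutions with $(x_i-y_j)/D\in\mathcal S$
have measure $\lessapprox|\mathcal S|/M$. Indeed, once the six progressions are fixed,
there are $\lessapprox M^2|\mathcal S|$ choices for $x_i$, $y_j$ and one further
coordinate. We refer to this as the \emph{crude bound}.

Let $\sm_T(n)$ be the largest divisor of $n$ composed of primes $p\le T$. We call $n$
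\emph{$T$-rough} if $\sm_T(n)=1$. For a solution, put
$d=\gcd(x_1-y_1,x_2-y_2,x_3-y_3)$. For a prime power $q$, let $\sigma(q)$ be the sum of
$\mu(m)\mu(n)$ over $m\ne n$ with $q\mid m-n$, where $m$ and $n$ range over
$\bigcup_{q\nmid D_j}A_j$.

\begin{lemma}\label{lem:smooth}
Let $T=N^c$, where $0<c\le\frac12$ is fixed. For large $N$, and with absolute implied
constants,
\begin{equation*}
  \sum_{p\le T}\sum_{l\ge1}\sigma(p^l)\log p\ll\log T,\qquad
  \int_{\mathrm{local}}\log\sm_T(d/D)\,d\nu\ll L\log T .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mu_j$ be $\mu$ conditioned on $A_j$, and put $\delta_j=\sum_n\mu_j(n)^2\approx1/M$.
By Cauchy--Schwarz,
\begin{equation*}
  \sigma(q)\le\sum_{q\nmid D_j}\mu(A_j)\sum_{r\bmod q}\mu_j(r+q\Z)^2 .
\end{equation*}
Only $q\le N$ matter, so the diagonal terms $\delta_j$ contribute
$\lessapprox T/M=o(1)$ to the first sum. Let $n_j+D_jt$ and $n_j+D_jt'$ be independent with
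law $\mu_j$. It remains to bound the expectation of $\one_{t\ne t'}\log\sm_T(t-t')$.

We argue as in Gallagher's larger sieve~\cite{Gallagher}. The probability that $t\ne t'$
and $p\mid t-t'$ is at least $1/p-\delta_j$. So the expectation is at most
\begin{equation*}
  \log M-\sum_{T<p\le1/\delta_j}\Big(\frac1p-\delta_j\Big)\log p=\log T+o(L).
\end{equation*}

For the second bound, write $\log\sm_T(d/D)$ as the sum of $\log p$ over the $q=p^l$ with
$p\le T$, $q\mid d$ and $q\nmid D$. The $q$ dividing one of the six steps contribute at
most $\sum\log(D_j/D)=o(L)$, and $\nu$ has total mass $O(L)$. For any $q$, put
$g=\Pi_q|\sum_{q\nmid D_j}U_j|^2$. The solutions for which $q$ divides $d$ but none of the
six steps have measure at most $\int(g-\bar g)^3$. This is $\ll L\sigma(q)$
by~\eqref{eq:cube}, and we apply the first bound.
\end{proof}

We now fix integers $K\ge2$ and $k\ge100K$, and put $Y=N^{1/k}$.

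\begin{lemma}\label{lem:gcd}
The local solutions with $d/D>MY^{-20K}$ have measure $O(L/K)+O_K(L/k)+o(L)$.
\end{lemma}

\begin{proof}
Let $Z=Y^{22K}$. Let $\mathcal Q$ be the set of $Y$-rough $q\in[MY^{-21K},N]$ which are
coprime to every $D_j$ and have $\sm_Z(q)\le Z^K$. Apply Lemma~\ref{lem:smooth} with $T=Y$
and $T=Z$. Apply the crude bound to the multiples of the $\lessapprox1$ primes $p>Y$ which
divide some $D_j$. Outside a set of measure $O(L/K)$, we find that the $Y$-rough part of
$d/D$ lies in $\mathcal Q$.

We claim that the matrix $(\dd(i,j)^{-\varrho})$ is positive semidefinite for every
$\varrho>0$. With $z_j=n_j+\sqrt{-1}\,D_jM$, we have
\begin{equation*}
  \dd(i,j)^{-2}=\frac{D_{ij}^2}{D_iD_j}\cdot
  \frac{4\operatorname{Im}z_i\operatorname{Im}z_j}{|z_i-\bar z_j|^2}.
\end{equation*}
Now $\log(D_iD_j/D_{ij}^2)=\sum_{\mathcal C}(\one_{P_i\subset\mathcal C}-\one_{P_j\subset\mathcal C})^2\log p$,
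where $\mathcal C$ runs over the residue classes modulo all prime powers $p^l$. So positive
powers of the first factor are Gaussian kernels. Positive powers of the second are, up to
diagonal scaling, squared moduli of the Gram kernels
$\int_0^\infty t^{c-1}e(tz_i)\overline{e(tz_j)}\,dt$ with $c>0$. The claim follows from the
Schur product theorem.

Take $\varrho=1/\log\Delta_1$. Since $\dd(j,j)=1$, the function
\begin{equation*}
  g=\sum_{i,j}\dd(i,j)^{-\varrho}\,U_i\overline{U_j}
\end{equation*}
is a density with nonnegative Fourier coefficients. Within a local solution we have
$\dd(i,j)^{-\varrho}\gg1$. It therefore suffices to bound $\sum_{q\in\mathcal Q}\int G_q^3$,
where $G_q=\Pi_qg-\bar g$. A class modulo $q\in\mathcal Q$ contains at most
$R(Y^{21K}+1)\le Z$ points of the support of $b$, so $\Pi_qg\le Z$. We split at
$\Delta_2=(RL)^2$.

Consider the map $f\mapsto(\Pi_qf-\int f\,dx)_{q\in\mathcal Q}$, composed with a de la
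Vall\'ee Poussin cutoff in $x$ which fixes frequencies up to $N$ and removes those above
$2N$. It is bounded from $L^\infty(\T^2)$ to $L^\infty(\T^2\times\mathcal Q)$. It has norm
$O_k(1)$ on $L^2$, since a positive integer up to $2N$ has $O_k(1)$ $Y$-rough divisors.
By real interpolation~\cite[Chapter~5]{BL} it has norm $O_k(1)$ on $L^{3,\infty}$. Since
$\|g\|_{L^{3,\infty}}\ll1$, we obtain
\begin{equation*}
  \sum_{q\in\mathcal Q}\int_{|G_q|\le\Delta_2}|G_q|^3\ll_k\log\Delta_2=o(L).
\end{equation*}

Let $\sum'$ denote a sum over odd primes dividing no $D_j$. Since $\sum_j\log D_j\le RL$,
we have $\Pi_qg\ll\sum'_{2\ell<\Pi_qg}\log\ell$ wherever $G_q>\Delta_2$.
By~\eqref{eq:prime}, the remaining contribution is
\begin{equation*}
  \ll\sum_{i,j}\dd(i,j)^{-2\varrho}\sum_{\substack{m\in A_i,\ n\in A_j\\m\ne n}}\mu(m)\mu(n)\,
  \#\{q\in\mathcal Q:q\mid m-n\}\sideset{}{'}\sum_{\substack{\ell\le Z\\\ell\mid m-n}}\log\ell .
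\end{equation*}
The terms with $\dd(i,j)>Y$ give $O_k(Y^{-2\varrho}L)=o(L)$.

In the other terms, $h=(m-n)/D_{ij}$ is $O(MY)$. Any $q\in\mathcal Q$ dividing $m-n$ divides
$h$, with cofactor less than $Z$. If one such $q$ exists, then $\sm_Z(h)\le Z^{K+1}$, and
every such $q$ is determined by the $Y$-rough divisor $\sm_Z(q)$ of $\sm_Z(h)$. So there
are $O_K(1)$ of them. By Lemma~\ref{lem:smooth}, these terms give
$O_K(\log Z)=O_K(L/k)$.
\end{proof}

\section{Estimates for the Structured Part}\label{sec:structured}

In this section, we prove the sharp bound for the function $\Psi$ of~\eqref{eq:Psi}.

\begin{proposition}\label{prop:structured}
If $b$ is structured at length $M$ and $\Delta\approx1$, then
\begin{equation*}
  \|\Psi\|_2^2\le C_0\|b\|_2^6\log M+o(L).
\end{equation*}
\end{proposition}

We treat the real place, the small primes and the large primes in turn.

\subsection{The Real Place}

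For a solution~\eqref{eq:param} with $\xi\eta\ne0$, put $\lambda=\xi'/\xi=\eta/\eta'$. Then
\begin{equation*}
  \zeta(\bx)=(1+\lambda\omega^2)(\xi+\omega^2\eta'),\qquad
  \zeta(\by)=(\lambda+\omega^2)(\xi+\omega^2\eta').
\end{equation*}
Thus $\by$ is obtained from $\bx$ by a rotation about the axis $(1,1,1)$, through the angle
$\theta(\lambda)=\arg\frac{\lambda+\omega^2}{1+\lambda\omega^2}$. The map $\theta$ is a
diffeomorphism from $\mathbb{R}\cup\{\infty\}$ to the circle, with $\theta(1)=0$ and
$|\theta'(1)|=\sqrt3$. For fixed $\lambda$, the linear maps from $(s,\xi,\eta)$ to $\bx$ and to
$\by$ have determinant
\begin{equation}\label{eq:det}
  \pm(1-\lambda-\lambda^{-1}),
\end{equation}
while the maps to $X$ and to $X'$ have determinant $\pm1$.

Fix a small $\epsilon>0$. The function $\frac{2\pi}{\epsilon}(1-|\theta|/\epsilon)_+$ on the
circle has mean $1$ and nonnegative Fourier coefficients. Let $\phi(\lambda)$ be its value at
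$\theta(\lambda)$. Then $\phi$ is supported near $1$, and
\begin{equation}\label{eq:I}
  I_\epsilon:=\int_0^\infty\phi(\lambda)\,\frac{d\lambda}{\lambda}\longrightarrow\frac{2\pi}{\sqrt3}
  \qquad(\epsilon\to0).
\end{equation}

\begin{lemma}\label{lem:real}
For a suitable $\Delta_1\approx1$, we have
$\|\Psi\|_2^2\le\int_{\mathrm{local}}\phi(\lambda)\,d\nu+O_\epsilon(1)$.
\end{lemma}

\begin{proof}
Group the triples $\bx$ occurring in $\Psi$ by their sum and by $|\zeta(\bx)|$. Then
$\|\Psi\|_2^2$ is the sum of the squares of the total weights of the groups. By positive
definiteness, inserting the weight $\phi$ can only increase the term of a group with
$\zeta\ne0$. The trivial solutions then contribute $O_\epsilon(1)$.

It remains to remove the solutions which are not local. The three progressions of $\bx$ have
a hull of length $\lessapprox M$ and step $D'$, say. Define $D''$ in the same way for $\by$,
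and write $D'/D''=h'/h''$ in lowest terms. The positive integer $|\zeta(\bx)/D'|^2$ is
$\lessapprox M^2$ and is divisible by $h''$. This leaves $\lessapprox M^3/h''$ choices for $\bx$.
By symmetry, the solutions with $\max(h',h'')>T$ have measure $\lessapprox1/T$.

Since $\bx$ and $\by$ have the same sum, the two hulls lie in intersecting intervals, and
$\gcd(D',D'')$ divides $3(x_1-y_1)$. If $\max(h',h'')\le T$, the hull of all six progressions
therefore has length $\lessapprox TM$. We take $T\approx1$ large enough.
\end{proof}

Consider a local solution with $\phi(\lambda)\ne0$, and write $\lambda=v_2/v_1$ with $v_1,v_2$
positive and coprime. Since $D$ divides $\xi,\eta,\xi',\eta'$, there are integers $u_1,u_2$ with
\begin{equation*}
  \xi=Du_1v_1,\qquad\eta=Du_2v_2,\qquad\xi'=Du_1v_2,\qquad\eta'=Du_2v_1 .
\end{equation*}
Each of $u_1,u_2,v_1,v_2$ divides $d/D$ after a suitable permutation of $\by$. Explicitly, one
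matches $(x_1,x_2,x_3)$ with $(y_1,y_3,y_2)$, $(y_3,y_2,y_1)$, $(y_2,y_3,y_1)$ and
$(y_3,y_1,y_2)$, respectively.

Call the solution \emph{good} if $|\xi|,|\eta|\ge DM/Y$ and each $n\in\{u_1,u_2,v_1,v_2\}$
satisfies
\begin{equation*}
  |n|\le MY^{-20K},\qquad\sm_Y(n)\le Y^K .
\end{equation*}
By Lemmas~\ref{lem:smooth}, \ref{lem:gcd} and~\ref{lem:real} and the crude bound,
\begin{equation}\label{eq:good}
  \|\Psi\|_2^2\le\int_{\mathrm{good}}\phi\,d\nu+O_\epsilon(L/K)+O_{\epsilon,K}(L/k)+o(L).
\end{equation}
For a good solution, write $v_i=r_iq_i$ with $r_i=\sm_Y(v_i)$. Then
\begin{equation}\label{eq:range}
  r_i\le Y^K,\qquad Y^{20K-1}\le r_iq_i\le MY^{-20K}.
\end{equation}

\subsection{The Small Primes}

Fix $r_1$ and $r_2$, and let $S$ be the set of primes dividing $r_1r_2$. Put
$\Z_S=\prod_{p\in S}\Z_p$. For $(s,\xi,\eta,\kappa)\in\Z_S^3\times\Z_S^\times$, put
$\lambda=\kappa r_2/r_1$, $\xi'=\lambda\xi$ and $\eta'=\eta/\lambda$, and define six coordinates
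by~\eqref{eq:param}. Let $\Omega$ be the set on which $\xi,\eta,\xi',\eta'$ are integral and
nonzero at every $p\in S$. We use Haar probability measure on each factor. A good solution with
these $r_1,r_2$ gives a point of $\Omega$, with $\kappa=q_2/q_1$.

Given a point of $\Omega$ and $p\in S$, let $\alpha,\beta,\alpha',\beta'$ be the valuations of
$\xi,\eta,\xi',\eta'$, so that $\alpha+\beta=\alpha'+\beta'$. Put
\begin{equation*}
  J=\max(\alpha,\beta,\alpha',\beta'),\qquad H=\lfloor(\alpha+\beta)/2\rfloor,\qquad m=J+1-H .
\end{equation*}
If $\alpha\le\beta$, take the class of $s+\eta$ modulo $p^{m+H}$, and the classes of $s+\xi$ and
$s+\xi+\eta$ modulo $p^{m+\beta}$. If $\alpha>\beta$, interchange the roles of $\xi$ and $\eta$.
Apply the same rule to $X'$, using $\alpha'$ and $\beta'$.

Doing this for all $p\in S$ gives boxes $\mathcal B=\mathcal C_1\times\mathcal C_2\times\mathcal C_3\ni X$
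and $\mathcal B'=\mathcal C_4\times\mathcal C_5\times\mathcal C_6\ni X'$. The \emph{cell} of the point is
the subset of $\Omega$ on which $X\in\mathcal B$ and $X'\in\mathcal B'$. All the moduli at $p$ are
multiples of $p^{J+1}$, so the four valuations are constant on a cell. Hence the cells partition
$\Omega$.

\begin{lemma}\label{lem:fiber}
Fix a cell, and put
\begin{equation*}
  T=\prod_{p\in S}p^{m+|\alpha'-\beta'|},\qquad T'=\prod_{p\in S}p^{m+|\alpha-\beta|}.
\end{equation*}
For each $X\in\mathcal B$, the $\kappa$ which give a point of the cell form one reduced class modulo
$T$. This class depends only on $X$ modulo $\prod_{p\in S}p^{m+J+\ord_p(r_1r_2)}$. The same holds
for $X'\in\mathcal B'$, with $T'$ in place of $T$.
\end{lemma}

\begin{proof}
We work at one prime, and suppose that $\alpha\le\beta$, so that $\alpha\le H\le\beta$. On
$\mathcal B$, the value of $\eta$ is fixed modulo $p^{m+\beta}$, and $\xi$ and $s$ are fixed modulo
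$p^{m+H}$. So $s$ lies in a fixed class modulo $p^{m+H}$, and $\xi\eta$ lies in a fixed coset of
$1+p^m\Z_p$.

Conversely, fix $s$ and $\xi\eta$ in this class and this coset. Suppose that $s+\xi\in\mathcal C_1$.
This confines $\xi$ to exactly one coset of $1+p^{m+\beta-\alpha}\Z_p$, and forces $\xi$ to have the
correct value modulo $p^{m+H}$. Then $\eta$ has the correct value modulo $p^{m+\beta}$, and so
$X\in\mathcal B$.

The same two statements hold for $\mathcal B'$, with the same class for $s$ and the same coset for
$\xi'\eta'$, because $m$ and $H$ are the same. Given $X\in\mathcal B$, the condition $X'\in\mathcal B'$ is
thus equivalent to $s+\lambda\xi\in\mathcal C_4$ if $\alpha'\le\beta'$, and to
$s+\eta/\lambda\in\mathcal C_5$ otherwise. This proves the assertions for $X$, and those for $X'$
follow by symmetry.
\end{proof}

We write $\varphi$ for Euler's function.

\begin{lemma}\label{lem:cells}
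For any measure $\tilde\mu$ on $\Z$ of finite total mass,
\begin{equation*}
  \sum_{\mathrm{cells}}\bigg(\frac{\tilde\mu^{\otimes3}(\mathcal B)\,\tilde\mu^{\otimes3}(\mathcal B')}
  {\varphi(T)\varphi(T')}\bigg)^{1/2}\le\frac{\tilde\mu(\Z)^3}{r_1r_2}.
\end{equation*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fiber}, the volume of a cell equals both $|\mathcal B|/\varphi(T)$ and
$|\mathcal B'|/\varphi(T')$. So the sum equals
\begin{equation*}
  \int_\Omega\prod_{i=1}^6\Big(\frac{\tilde\mu(\mathcal C_i)}{|\mathcal C_i|}\Big)^{1/2}.
\end{equation*}
Fix $\kappa$ and apply Cauchy--Schwarz, now separating the coordinates of $\bx$ from those of $\by$.
By~\eqref{eq:det}, we have $ds\,d\xi\,d\eta=d\bx/(r_1r_2)$.

Suppose that $p\mid r_2$. Then $\bx=(s+\xi,\ s+\lambda\eta',\ s+\lambda\xi+\eta')$ is the image of
$(s,\xi,\eta')$ under an element of $\mathrm{GL}_3(\Z_p)$. So the four valuations do not change when
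$\bx$ is altered by a multiple of $p^{J+1}$. If $p\mid r_1$, we use $(s,\xi',\eta)$ instead.

It follows that the boxes $\mathcal C_1\times\mathcal C_2\times\mathcal C_6$ partition the range of $\bx$. The
integral over $\bx$ is therefore at most $\tilde\mu(\Z)^3/(r_1r_2)$. The same argument applies to
$\by$.
\end{proof}

\subsection{The Large Primes}

We will apply Lemma~\ref{lem:cells} to
\begin{equation*}
  \tilde\mu=\mu+\frac1{RLM}\sum_j\one_{P_j},\qquad\tilde\mu(\Z)=\|b\|_2^2+\frac1L .
\end{equation*}
With $q$ running over $Y$-rough integers, put
\begin{equation*}
  \Sigma=I_\epsilon\prod_{p\le Y}\Big(1-\frac1p\Big)\sum_{q\le M/r_1}\frac1q .
\end{equation*}

\begin{lemma}\label{lem:rough}
Uniformly in $r_1$, $r_2$ and the cell, the sum of $\phi(\lambda)\mu^{\otimes3}(X)$ over the good
solutions in the cell is at most
\begin{equation*}
  \big(1+O(e^{-K})+o(1)\big)\,\Sigma\,\frac{\tilde\mu^{\otimes3}(\mathcal B)}{\varphi(T)}.
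\end{equation*}
The same holds with $X',\mathcal B',T'$ in place of $X,\mathcal B,T$.
\end{lemma}

\begin{proof}
Fix the sets $A_{j_1},A_{j_2},A_{j_3}$ containing the coordinates of $X$. We may assume that some good
solution in the cell has this form. Let $n_0+D't$ parametrize the hull of
$P_{j_1}\cup P_{j_2}\cup P_{j_3}$, which has length $\approx M$, and let $X$ correspond to
$(t_1,t_2,t_3)$. Since $D'/D\lessapprox1$ is less than $Y$, every such solution has $q_1\mid t_3-t_2$ and
$q_2\mid t_3-t_1$.

For a good solution and $p\in S$, put $l_p=\ord_p(\xi\eta/D^2)\ge1$. Then $\prod_{p\in S}p^{l_p}\le Y^{4K}$.
The four valuations lie between $\ord_pD$ and $\ord_pD+l_p$, so $m\le2l_p$. It follows that
$T\le Y^{12K}$, and that the class of $\kappa$ in Lemma~\ref{lem:fiber} depends only on the $t_i$ modulo
\begin{equation*}
  Q=\prod_{p\in S}p^{m+J+\ord_p(r_1r_2)-\ord_pD'}\le Y^{16K}.
\end{equation*}
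The condition $X\in\mathcal B$ confines $t_i$ to a class modulo some $Q_i\mid Q$. This class meets
$P_{j_i}$, so $\tilde\mu(\mathcal C_i)\gtrapprox1/Q_i$.

Split into $Q^3/(Q_1Q_2Q_3)$ cases according to the $t_i$ modulo $Q$. In each case, let $f_i(t)$ be the
corresponding restriction of $\mu$, let $\|f_i\|_1$ be its mass, and let $f_i(t;q)$ be the mass of the
class of $t$ modulo $q$. A solution is determined by $X$, $q_1$ and $q_2$, so the contribution of this
case is at most
\begin{equation}\label{eq:case}
  \sum_{q_1,q_2}\phi\Big(\frac{r_2q_2}{r_1q_1}\Big)\sum_tf_3(t)\,f_2(t;q_1)\,f_1(t;q_2).
\end{equation}
Here $q_1,q_2$ are $Y$-rough and satisfy~\eqref{eq:range}, and $q_2/q_1$ lies in a fixed reduced class
modulo $T$.

For $Y$-rough $q\le MY^{-20K}$ we have $f_i(t;q)\lessapprox1/(Qq)$. Write
$f_i(t;q)=\|f_i\|_1/q+E_i(t;q)$. Every divisor of $q$ other than $1$ exceeds $Y$ and is coprime to $Q$.
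Thus Parseval's identity and the large sieve~\cite[Theorem~7.11]{IK} give, for $V\le MY^{-20K}$,
\begin{equation*}
  \sum_{\substack{V<q\le2V\\q\ Y\text{-rough}}}\ \sum_{t\bmod q}|E_i(t;q)|^2
  \lessapprox\Big(\frac{M}{QY}+V\Big)\|f_i\|_2^2\lessapprox\frac1{Q^2Y}.
\end{equation*}
By Cauchy--Schwarz, $\sum_qq^{-1}\sum_{t\bmod q}|E_i(t;q)|\lessapprox Q^{-1}Y^{-1/2}$. When one of $q_1,q_2$
is fixed, the sum of the reciprocal of the other over the support of $\phi$ is $O(1/T)$.
Hence~\eqref{eq:case} equals
\begin{equation*}
  \|f_1\|_1\|f_2\|_1\|f_3\|_1\sum_{q_1,q_2}\frac{1}{q_1q_2}\,\phi\Big(\frac{r_2q_2}{r_1q_1}\Big)
  +O\Big(\frac{N^{o(1)}}{Q^3TY^{1/2}}\Big).
\end{equation*}

For fixed $q_1$, we have $q_2\asymp r_1q_1/r_2\ge TY^{6K}$. We apply the fundamental lemma of the
sieve~\cite[Lemma~6.3]{IK}, with level $Y^K$, to the class of $q_2$ modulo $T$. This bounds the double sum
by $(1+O(e^{-K})+o(1))\Sigma/\varphi(T)$.

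Now sum over the cases and over the $\lessapprox1$ triples $(j_1,j_2,j_3)$. The products
$\prod\|f_i\|_1$ sum to at most $\mu^{\otimes3}(\mathcal B)$. The errors total
$\lessapprox Y^{-1/2}\tilde\mu^{\otimes3}(\mathcal B)/T$, which is acceptable because $\Sigma\gg1/L$. The proof
for $X'$ is identical, except that $q_2\mid t_3-t_2$ and $q_1\mid t_3-t_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structured}]
The weight of a solution is $(\mu^{\otimes3}(X)\mu^{\otimes3}(X'))^{1/2}$. We apply Cauchy--Schwarz within each
cell, followed by Lemmas~\ref{lem:rough} and~\ref{lem:cells}. This gives
\begin{equation*}
  \int_{\mathrm{good}}\phi\,d\nu\le\big(1+O(e^{-K})+o(1)\big)\,\tilde\mu(\Z)^3\sum_{r_1,r_2}\frac{\Sigma}{r_1r_2}.
\end{equation*}
As $r_2$ is $Y$-smooth and coprime to $r_1$, we have
$\prod_{p\le Y}(1-1/p)\sum_{r_2}1/r_2\le\varphi(r_1)/r_1$. Also $\varphi(q)/q=1+o(1)$ for $Y$-rough $q\le N$.
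Writing $v=r_1q$, we find that
\begin{equation*}
  \sum_{r_1,r_2}\frac{\Sigma}{r_1r_2}\le(1+o(1))I_\epsilon\sum_{v\le M}\frac{\varphi(v)}{v^2}
  =\Big(\frac6{\pi^2}+o(1)\Big)I_\epsilon\log M .
\end{equation*}
Insert this into~\eqref{eq:good}. Let $N\to\infty$, then $k\to\infty$, then $K\to\infty$, and finally
$\epsilon\to0$. The proposition follows from~\eqref{eq:I}, since $\frac6{\pi^2}\cdot\frac{2\pi}{\sqrt3}=C_0$.
\end{proof}

\section{Proofs of the Main Theorems}

In this section, we show that Gaussians give the matching lower bound, and then combine our estimates.

\begin{lemma}\label{lem:lower}
We have $K_6(N)^6\ge(C_0+o(1))L$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. If $f$ is a Gaussian, then $F=f^{\otimes3}$ is invariant under rotations about $(1,1,1)$.
By truncating a narrow Gaussian, we obtain a continuous $f\ge0$ of compact support in $(0,1)$, with
$\|f\|_2=1$ and $\langle F,F\circ\mathcal R\rangle\ge1-\epsilon$ for all these rotations $\mathcal R$. Take
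$a_n=N^{-1/2}f(n/N)$, so that $\|a\|_2\to1$.

Let $\lambda=v_2/v_1$ be in lowest terms, with $1\le v_1\le N^{1-\epsilon}$ and
$\epsilon\le|\lambda|\le1/\epsilon$. The solutions~\eqref{eq:param} with this $\lambda$ are given by $s\in\Z$ and
nonzero $\xi\in v_1\Z$, $\eta\in v_2\Z$. Their total weight is a Riemann sum. By~\eqref{eq:det}, it is at least
\begin{equation*}
  \frac{1-\epsilon+o(1)}{|v_1v_2|\,|1-\lambda-\lambda^{-1}|}=\frac{1-\epsilon+o(1)}{v_1^2-v_1v_2+v_2^2},
\end{equation*}
uniformly in $\lambda$. Summing over $v_1$ and $v_2$ gives
\begin{equation*}
  \Lambda(a)\ge\big((1-\epsilon)^2+o(1)\big)\frac{6L}{\pi^2}
  \int_{\epsilon\le|\lambda|\le1/\epsilon}\frac{d\lambda}{1-\lambda+\lambda^2}.
\end{equation*}
The integral tends to $2\pi/\sqrt3$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:spread}]
Let $C^*=\limsup K_6(N)^6/L$, so that $C_0\le C^*\le3$. Take any unit sequences with $\Lambda(a)/L\to C^*$ along
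some sequence of $N$. Since $\Lambda(a)\le\Lambda(|a|)$, we may assume that $a\ge0$.
Proposition~\ref{prop:decomp}, with $C=C^*$, and Proposition~\ref{prop:structured} give
\begin{equation*}
  C_0\le C^*\le C_0\,\gamma\,m_0^3+\tfrac{21}{10}(1-m_0)^3 .
\end{equation*}
Since $\gamma\le1$ and $\frac{21}{10}<C_0$, this forces $m_0=\gamma=1$ and $C^*=C_0$. Together with
Lemma~\ref{lem:lower}, this proves Theorem~\ref{thm:main}.

The same argument applies to any subsequence of the sequences in Theorem~\ref{thm:spread}. It produces a further
subsequence on which the $n$ with $|a_n|^2\approx1/N$ carry mass $1-o(1)$. This proves Theorem~\ref{thm:spread}.
\end{proof}

\end{document}
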